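# Optimal testing of high dimensional covariance matrices against arbitrary alternatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the minimax separation rate for testing $H_0:\Sigma=I$ from $n$ Gaussian vectors in dimension $p$, against well conditioned alternatives of arbitrary structure and for all $n$ and $p$. The rate is governed by the minimum of the energy $\iint\det(I-AB)^{-n/2}\,\pi(dA)\,\pi(dB)$ over priors on the perturbation $\Sigma-I$. This is the quantity in the usual chi-square lower bound. A test built from the minimizing prior is shown to match that bound in every case, up to a universal constant. The same energy gives the optimal rate for testing equality of two unknown covariance matrices. Versions for composite null hypotheses and unbounded spectra are also proved. For Gaussian means, the chi-square bound is within a factor $\sqrt2$ of the threshold for consistent detection for every alternative, and this factor is best possible.

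## 1. Introduction

Much of multivariate analysis rests on assumptions about a covariance matrix, and these assumptions have to be tested. Let $X_1,\dots,X_n$ be independent $N_p(0,\Sigma)$ vectors and consider
$$H_0:\Sigma=I\qquad\text{against}\qquad H_1:\Sigma-I\in\mathcal A,\tag{1}$$
where $\mathcal A$ is a given set of symmetric matrices. A null hypothesis $\Sigma=\Sigma_0$ reduces to (1) by whitening. The set $\mathcal A$ describes both the size of the departure and what is known about its form. Existing optimality results can be grouped as follows.

- *Unstructured alternatives.* Cai and Ma [10] showed that the separation rate in Frobenius norm is $\sqrt{p/n}$ when $p/n$ is bounded, using a test related to that of Chen, Zhang and Zhong [12]. Power envelopes in the proportional regime were found by Onatski, Moreira and Hallin [21] for a single spike, and by Hansen, Ploberger and Tong [14] for a dense Gaussian prior.
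- *Particular structures.* Optimal or nearly optimal tests are known for sparse spikes [6, 11], for correlated subsets of coordinates [2], and for entries that decay away from the diagonal [8].
- *Two samples.* Li and Chen [19] proposed a test for dense differences. Cai, Liu and Xia [9] gave one that is rate optimal for sparse differences.

The standard route to a lower bound is to choose a prior on the alternative and bound the chi-square divergence of the resulting mixture from the null. A matching test is then designed for the problem at hand. Gaussian means have been treated in the same way, one family of alternatives at a time [1, 4, 13, 15, 16, 24]. The divergence can be large even when no test succeeds, and it is often necessary to truncate the likelihood ratio [15, 22]. In several spiked models, Banks et al. [3] found limiting regimes in which their upper and lower bounds differ by a factor $\sqrt2$. We know of no earlier theorem asserting that the chi-square method is sharp for a general alternative.

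Cai and Ma [10] ended by asking about optimality against structured alternatives, under other norms, and for two samples. The present paper treats these questions together, and its contribution has three parts.

First, the plain chi-square bound, optimized over the prior, is always attained up to a constant factor in the size of a well conditioned signal. This gives one formula for the separation rate of every star-shaped class in every norm. The constants are universal, and no relation between $n$ and $p$ is needed.

Second, the same formula gives the separation rate of the two-sample problem. An unknown common covariance matrix of bounded norm therefore costs only a constant factor, whatever the structure of the difference.

Third, the principle extends to composite nulls, to unbounded spectra and to Gaussian means. For means we find the optimal universal constant.

The proofs use two known Gaussian inequalities: the dimension-free Harnack inequality of Wang [23], and a concentration inequality of Maurey [20]. Wang combined his inequality with Gaussian integrability to bound diffusion semigroups. The new step is to apply such a combination under the alternative, to the function dual to the chi-square minimization problem.

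Section 2 sets up the notation and the lower bound. Section 3 constructs the tests and states the main theorems. Section 4 evaluates the energy for structured alternatives, and Section 5 discusses what remains open. Proofs are in Section 6.

## 2. Lower bound

Write $\|A\|$ for the spectral norm, $\|A\|_F$ for the Frobenius norm, and $X$ for the $p\times n$ data matrix. Throughout, $I+A$ is positive definite for $A\in\mathcal A$. Let $P_A$ be the law of $X$ when $\Sigma=I+A$, and let $\mathsf E_A$ be the corresponding expectation. The minimax risk of (1) is
$$R_n(\mathcal A)=\inf_\phi\Big\{\mathsf E_0\phi+\sup_{A\in\mathcal A}\mathsf E_A(1-\phi)\Big\},$$
where $\phi$ ranges over all tests. For a prior $\pi$ put $L_\pi=\int(dP_A/dP_0)\,\pi(dA)$. Define the *energy*
$$\mathcal E_n(\mathcal A)=\inf_\pi\mathsf E_0L_\pi^2\in[1,\infty].$$
Here and below, infima are over finitely supported priors unless stated otherwise. The empty set has infinite energy and zero risk.

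The following bound is classical; see [15].

**Proposition 1 (Lower bound).** *For all $n$, $p$ and $\mathcal A$,*
$$R_n(\mathcal A)\ge\max\Big\{\frac1{1+\mathcal E_n(\mathcal A)},\ 1-\frac12\sqrt{\mathcal E_n(\mathcal A)-1}\Big\}.$$

The energy is the value of a convex quadratic program with an explicit kernel.

**Lemma 1.** *Suppose that $\mathcal A$ is nonempty and $\sup_{\mathcal A}\|A\|<1$.*

(a) *We have*
$$\mathcal E_n(\mathcal A)=\min_\pi\iint\det(I-AB)^{-n/2}\,\pi(dA)\,\pi(dB),\tag{2}$$
*where the minimum is over all probability measures on the closure of $\mathcal A$. A minimizer $\pi^*$ satisfies*
$$\int\det(I-AB)^{-n/2}\,\pi^*(dB)\ge\mathcal E_n(\mathcal A)\qquad\text{for every }A\in\mathcal A.\tag{3}$$

(b) *For $0<s\le1$, $\ \mathcal E_n(s\mathcal A)-1\le s^2\{\mathcal E_n(\mathcal A)-1\}$.*

(c) *If $\mathcal A=\{OA_0O^\top:O\in G\}$ for a compact group $G$ of orthogonal matrices, then*
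$$\mathcal E_n(\mathcal A)=\int_G\det(I-A_0OA_0O^\top)^{-n/2}\,dO,$$
*where $dO$ is the Haar probability measure.*

## 3. Upper bound

This section shows that Proposition 1 can be reversed once the perturbations are shrunk by a constant factor.

### 3.1. Test statistic

Suppose that $I+A\preceq\kappa I$ for all $A\in\mathcal A$, where $\kappa\ge1$. Fix $0<t<1/(\kappa+1)$, and let $\pi^*$ minimize (2) for the shrunken set $t\mathcal A$. With $Z$ a $p\times n$ matrix of independent standard normal variables, define
$$T(X)=\frac{\mathsf E_Z\big[L_{\pi^*}\big(\sqrt t\,X+\sqrt{1-t}\,Z\big)^2\big]}{\mathcal E_n(t\mathcal A)},\qquad\psi_\alpha=\mathbf 1\{T(X)>1/\alpha\}.\tag{4}$$
Under $H_0$ the statistic is nonnegative and has mean one. Hence $\psi_\alpha$ has level $\alpha$ for every $n$ and $p$.

### 3.2. Power of the test

**Theorem 2 (Upper bound).** *Let $\lambda=\kappa t/(1-t)$, so that $0<\lambda<1$. For all $n$, $p$ and $\alpha\in(0,1)$,*
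$$\sup_{A\in\mathcal A}\mathsf E_A(1-\psi_\alpha)\le\{\alpha\,\mathcal E_n(t\mathcal A)\}^{-(1-\lambda)/(2\lambda)}.$$
*Consequently $R_n(\mathcal A)\le2\,\mathcal E_n(t\mathcal A)^{-(1-\lambda)/(1+\lambda)}$. In particular, if $\|A\|\le1/2$ on $\mathcal A$, then*
$$\frac1{1+\mathcal E_n(\mathcal A)}\ \le\ R_n(\mathcal A)\ \le\ \frac2{\mathcal E_n(\mathcal A/4)^{1/3}}.\tag{5}$$

Here is the idea of the proof. By (3), the normalized likelihood ratio has a large mean under every shrunken alternative. This alone does not give a test, because the mean may come from a rare event. However, wherever $T$ is small, the smoothed likelihood ratio is controlled at all other points, with a bound that grows like the exponential of the squared distance. If $T$ were small with appreciable probability under an alternative, Gaussian concentration would force the mean to be small. The details are in Section 6.2.

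We now express the result as a separation rate. Let $\mathcal C$ be a nonempty subset of $\{A:\|A\|\le1/2\}$ that is star-shaped, meaning that $s\mathcal C\subset\mathcal C$ for $0\le s\le1$. Sparse, banded and low rank perturbations, $\ell_q$ balls and ellipsoids all give such classes. For any norm $N$, put
$$\mathcal A(\varepsilon)=\{A\in\mathcal C:N(A)\ge\varepsilon\},\qquad\varepsilon_n=\sup\{\varepsilon\ge0:\mathcal E_n(\mathcal A(\varepsilon))\le2\}.\tag{6}$$

**Theorem 3 (Separation rate).** *For all $n$, $p$, $\mathcal C$ and $N$:*

(a) *if $0<b\le1$ and $\varepsilon<b\,\varepsilon_n$, then $R_n(\mathcal A(\varepsilon))\ge1-b/2$;*

(b) *if $b\ge1$ and $\varepsilon>4b\,\varepsilon_n$, then $R_n(\mathcal A(\varepsilon))\le2b^{-2/3}$.*

Thus $\varepsilon_n$ is the minimax separation rate.

**Remark 1.** The shrinkage in Theorem 2 must depend on $\kappa$. Take $\mathcal A=\{(\kappa-1)e_je_j^\top:j\le p\}$, fix $n$ and let $p\to\infty$. The law of large numbers gives $R_n(\mathcal A)\to1$, while $\mathcal E_n(t\mathcal A)=\infty$ as soon as $t\ge1/(\kappa-1)$.

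### 3.3. Gaussian means and the optimal constant

For $\mathcal M\subset\mathbb R^d$, let $R^G(\mathcal M)$ be the minimax risk for testing $N_d(0,I)$ against $\{N_d(\mu,I):\mu\in\mathcal M\}$. The corresponding energy is
$$\mathcal E^G(\mathcal M)=\inf_\pi\iint e^{\langle\mu,\tilde\mu\rangle}\,\pi(d\mu)\,\pi(d\tilde\mu).$$
Proposition 1, Lemma 1(b) and the identity in Lemma 1(c) have direct analogues in this model.

**Theorem 4.** *For every $d$, every $\mathcal M$ and every $0<t<1/2$,*
$$\frac1{1+\mathcal E^G(\mathcal M)}\ \le\ R^G(\mathcal M)\ \le\ 2\,\mathcal E^G(\sqrt t\,\mathcal M)^{-(1-2t)}.$$
*For every $t>1/2$ there are sets $\mathcal M_d$ with $\mathcal E^G(\sqrt t\,\mathcal M_d)\to\infty$ and $R^G(\mathcal M_d)\to1$.*

Whenever the energy diverges, consistent testing therefore becomes possible after the signal is multiplied by any constant larger than $\sqrt2$. No smaller constant works in general. For a single point $\mu$, the choice $t=1/4$ gives the bound $2e^{-|\mu|^2/8}$, which has the exact error exponent.

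**Remark 2.** The upper bounds in Theorems 2 and 4 remain true if each likelihood ratio is replaced, in both the energy and the statistic, by its projection on polynomials of degree at most $D$. The statistic is then a polynomial of degree at most $2D$. For an orbit of a group, the projected energy is the squared norm of the low-degree likelihood ratio [18]. Its divergence thus certifies a consistent polynomial threshold test at a signal larger by a constant factor.

### 3.4. Two samples

Suppose that we observe independent samples of sizes $n_1$ and $n_2$ from $N_p(0,\Sigma_1)$ and $N_p(0,\Sigma_2)$, where $\Sigma_1,\Sigma_2\preceq\kappa I$ are unknown. Let $R^{(2)}(\mathcal A)$ be the minimax risk for testing
$$H_0:\Sigma_1=\Sigma_2\qquad\text{against}\qquad H_1:\Sigma_1-\Sigma_2\in\mathcal A.$$

Put $n=\min(n_1,n_2)$ and $t=1/(4\kappa)$. Let $X$ and $Y$ hold $n$ observations from each sample. The useful fact is that the columns of the complex matrix $X+iY$ have second moment, taken without conjugation, equal to $\Sigma_1-\Sigma_2$. With $\pi^*$ a minimizer of (2) for $t\mathcal A$, define
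$$g(z)=\mathcal E_n(t\mathcal A)^{-1/2}\int e^{\frac12\operatorname{tr}(z^\top Bz)}\,\pi^*(dB),\qquad T^{(2)}=\mathsf E_W\Big|g\Big(\sqrt t\,(X+iY)+\frac W{\sqrt2}\Big)\Big|^2.\tag{7}$$
Here $W$ is a $p\times n$ matrix of independent circular complex Gaussian variables with $\mathsf E|W_{jk}|^2=1$. The function $g$ is the Bargmann transform [5] of the normalized likelihood ratio.

**Theorem 5 (Two samples).** *Let $\kappa\ge2$ and $\sup_{\mathcal A}\|A\|<1$. The lower bound of Proposition 1 holds for $R^{(2)}(\mathcal A)$. The test $\mathbf 1\{T^{(2)}>1/\alpha\}$ has level $\alpha$ over the whole null hypothesis, and*
$$R^{(2)}(\mathcal A)\le2\,\mathcal E_n\big(\mathcal A/(4\kappa)\big)^{-1/3}.$$
*Hence Theorem 3 holds for the two-sample problem, with the same $\varepsilon_n$ and with $4\kappa b$ in place of $4b$.*

### 3.5. Composite nulls and unbounded spectra

Let $\Theta_0$ and $\Theta_1$ be arbitrary nonempty sets of positive definite matrices, and let $R_n(\Theta_0,\Theta_1)$ be the minimax sum of the two error probabilities. Write $\Theta^t=\{I+t(\Sigma-I):\Sigma\in\Theta\}$ and
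$$\mathcal E_n(\Theta_0,\Theta_1)=\inf\int q_1^2/q_0,$$
where $q_j$ ranges over finite mixtures of the densities of $X$ with $\Sigma\in\Theta_j$.

To allow large eigenvalues, split $A=\Sigma-I$ into its positive and negative parts and write
$$X=A_+^{1/2}\xi+(I-A_-)^{1/2}Z,\tag{8}$$
with $\xi$ and $Z$ independent standard Gaussian matrices. Define $\mathcal E_n^\delta(\Theta_0,\Theta_1)$ in the same way as $\mathcal E_n(\Theta_0,\Theta_1)$, but allow $q_1$ to be conditioned on an event in $(A,\xi)$ of probability at least $\delta$. No conditioning on the noise $Z$ is allowed.

**Theorem 6.** (a) *If $\Sigma\preceq\kappa I$ on $\Theta_1$, with $\kappa\ge1$, and $t=1/(1+2\kappa)$, then*
$$\frac1{1+\mathcal E_n(\Theta_0,\Theta_1)}\le R_n(\Theta_0,\Theta_1)\le6\,\mathcal E_n(\Theta_0^t,\Theta_1^t)^{-1/5}.$$

(b) *Without any bound on the spectrum, for $0<\delta\le1$ and $t=1/3$,*
$$\frac\delta{1+\mathcal E^\delta_n(\Theta_0,\Theta_1)}\le R_n(\Theta_0,\Theta_1)\le\max\big\{4\delta,\ 6\,\mathcal E^\delta_n(\Theta_0^t,\Theta_1^t)^{-1/5}\big\}.$$

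**Remark 3.** Let $\mathcal L$ be a linear space of symmetric matrices containing $I$, as in tests of sphericity, independence or bandedness. Among matrices with spectrum in $[1/\kappa,\kappa]$, let $\Theta_0$ consist of those in $\mathcal L$, and let $\Theta(\varepsilon)$ consist of those at distance at least $\varepsilon$ from $\mathcal L$ in some norm. Then $\Theta_0^t\subset\Theta_0$ and $\Theta(\varepsilon)^t\subset\Theta(t\varepsilon)$. So $\mathcal E_n(\Theta_0,\Theta(\varepsilon))\to\infty$ is necessary for consistent testing at separation $\varepsilon$, and sufficient at separation $(1+2\kappa)\varepsilon$.

## 4. Structured alternatives

For a single orbit, Lemma 1(c) leaves nothing to optimize. For example, let $A_0$ be any pattern of covariances with $\|A_0\|\le1/2$, and suppose that the labels of the variables are unknown. Then (5) holds with
$$\mathcal E_n(\mathcal A)=\frac1{p!}\sum_\Pi\det(I-A_0\Pi A_0\Pi^\top)^{-n/2},$$
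where $\Pi$ ranges over permutation matrices. We now give two further simplifications.

### 4.1. A Euclidean form of the energy

Regard the symmetric matrices as a Euclidean space with inner product $\operatorname{tr}(AB)$. Then $\mathcal E^G(\sqrt n\,\mathcal A)$ is the energy of the sequence model in which $A$ is observed in white noise of level $n^{-1/2}$.

**Proposition 7.** *Suppose that $\|A\|_F\le2^{-1/2}$ for all $A\in\mathcal A$, or that $0\preceq A\preceq2^{-1/2}I$ for all $A\in\mathcal A$. Then, for all $n$ and $p$,*
$$\tfrac12\,\mathcal E^G\big(\tfrac12\sqrt n\,\mathcal A\big)\le\mathcal E_n(\mathcal A)\le2\,\mathcal E^G(\sqrt n\,\mathcal A).$$

Let $\mathcal C$ satisfy one of these conditions, and define $\varepsilon_n^G$ as in (6) from the energy of the sequence model. Proposition 7 and Lemma 1(b) give $\varepsilon_n^G/2\le\varepsilon_n\le4\varepsilon_n^G$. By Theorem 4 and the argument for Theorem 3, $\varepsilon_n^G$ is the separation rate of the sequence model. Known rates for Gaussian means therefore carry over to one-sample and two-sample covariance testing, however large $p/n$ is. For sparse spikes with $n\ge p$, a computational comparison of the two models was made in [7].

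As an illustration, let $\mathcal C$ consist of the matrices with $\|A\|_F\le1/2$ and at most $s$ nonzero entries on or above the diagonal. The rates in [4, 13] give, in Frobenius norm,
$$\varepsilon_n^2\asymp\frac sn\log\Big(1+\frac ps\Big),$$
whenever the right side is below a small absolute constant.

### 4.2. A spike of arbitrary structure

Let $V$ be any nonempty set of unit vectors, and consider the alternatives $\Sigma=I+\theta vv^\top$ with $v\in V$. Define
$$J(\theta)=\inf_\pi\iint\cosh^n(\theta\,v^\top\tilde v)\,\pi(dv)\,\pi(d\tilde v),\qquad\theta_n(V)=\sup\{\theta\ge0:J(\theta)\le2\}.$$

**Theorem 8.** *For every $r\in(0,1)$ there are positive constants $c_r$ and $C_r$, depending only on $r$, with the following property. For all $n$, $p$ and $V$, the minimax risk is at least $1-r$ if $\theta\le c_r\theta_n(V)$, and at most $r$ if $\theta\ge C_r\theta_n(V)$.*

No upper bound on $\theta$ is assumed. As a check, take $V$ to be the whole sphere. Every prior has $\mathsf E(v^\top\tilde v)^2\ge1/p$, so $J(\theta)\ge1+n\theta^2/(2p)$. The uniform prior on normalized sign vectors and the bound $\cosh x\le e^{x^2/2}$ give $J(\theta)\le(1-n\theta^2/p)^{-1/2}$ when $n\theta^2<p$. Hence $\theta_n\asymp\sqrt{p/n}$ for every value of $p/n$.

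## 5. Discussion

Finding the rate of a covariance testing problem has usually required both a prior and a test. The results above remove the second task, since the minimizing prior supplies the test. The remaining task is to evaluate a convex program. For a general class this can still be difficult, and the statistic (4) need not be computable in polynomial time.

The constant in Theorem 4 is optimal, but we do not claim this for the covariance constants. Theorem 6 is also less explicit than Theorems 2 and 5, because its energy involves a mixture in the denominator. It would be useful to know when the energy of a composite null can be replaced by that of a simple null, as happens for two samples.

Finally, we do not know whether a comparison like Proposition 7 holds for all indefinite perturbations of bounded spectral norm, say when $n$ exceeds a multiple of $\log p$. If it does, the separation rate depends only on the Euclidean geometry of the alternative.

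## 6. Proofs

### 6.1. Proofs of Proposition 1 and Lemma 1

If $q_0$ and $q_1$ are mixtures of null and alternative densities, the risk of every test is at least $\int\min(q_0,q_1)$. The Cauchy–Schwarz inequality gives
$$\int\min(q_0,q_1)\ge\int\frac{q_0q_1}{q_0+q_1}\ge\frac1{1+\int q_1^2/q_0},\qquad\int|q_1-q_0|\le\Big(\int\frac{q_1^2}{q_0}-1\Big)^{1/2}.\tag{9}$$
Since $\int\min(q_0,q_1)=1-\frac12\int|q_1-q_0|$, Proposition 1 follows.

For Lemma 1, a direct Gaussian integral gives
$$\mathsf E_0\Big[\frac{dP_A}{dP_0}\frac{dP_B}{dP_0}\Big]=\det(I-AB)^{-n/2}.$$
This kernel is continuous on the closure of $\mathcal A$, which is compact. The minimum in (2) is therefore attained and equals the infimum over finitely supported priors on $\mathcal A$. The derivative at $u=0$ of the energy of $(1-u)\pi^*+u\delta_A$ is nonnegative, which is (3).

By Appendix A.1,
$$\iint\det(I-s^2AB)^{-n/2}\,\pi(dA)\,\pi(dB)=1+\sum_{k\ge1}s^{2k}e_k(\pi),\qquad e_k(\pi)\ge0.$$
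This gives (b). In the mean model the same conclusion follows from $\mathsf E\langle\mu,\tilde\mu\rangle^k=\|\mathsf E\mu^{\otimes k}\|^2\ge0$.

Finally, $\mathsf E_0L_\pi^2$ is convex in $\pi$ and invariant under $G$. Averaging $\pi$ over $G$ cannot increase it, and (c) follows. ∎

### 6.2. Proofs of Theorems 2, 3 and 4

We work in $\mathbb R^d$; in the covariance problem $d=np$. Let $\gamma$ be the standard Gaussian measure, and let $d(x,S)$ be the Euclidean distance from $x$ to $S$. For $0<t<1$ define
$$Uf(x)=\mathsf Ef\big(\sqrt t\,x+\sqrt{1-t}\,Z\big),\qquad Z\sim\gamma.$$
For a probability measure $P$, let $P^t$ be the law of $\sqrt t\,X+\sqrt{1-t}\,Z$ when $X\sim P$. Thus $\int Uf\,dP=\int f\,dP^t$. Also $\gamma^t=\gamma$ and $(P_A)^t=P_{tA}$.

The next two lemmas are the inequalities of Maurey [20] and Wang [23] in the form we need. We include their short proofs.

**Lemma 2.** *Let $P$ be Gaussian with covariance at most $\kappa I$. For $0<\lambda<1$ and every Borel set $S$ with $P(S)>0$,*
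$$\int\exp\Big\{\frac{\lambda\,d(x,S)^2}{2\kappa}\Big\}\,P(dx)\le P(S)^{-\lambda/(1-\lambda)}.$$

*Proof.* The measure $P$ is the image of $\gamma$ under an affine map with Lipschitz constant $\sqrt\kappa$, so it suffices to treat $P=\gamma$ and $\kappa=1$. Let $\varphi$ be the density of $\gamma$, and put $u=e^{\lambda d(\cdot,S)^2/2}\varphi$ and $v=\mathbf 1_S\varphi$. The identity
$$|(1-\lambda)x+\lambda y|^2=(1-\lambda)|x|^2+\lambda|y|^2-\lambda(1-\lambda)|x-y|^2$$
shows that $\varphi((1-\lambda)x+\lambda y)\ge u(x)^{1-\lambda}v(y)^\lambda$ for all $x,y$. The Prékopa–Leindler inequality then gives $1\ge(\int u)^{1-\lambda}(\int v)^\lambda$. ∎

**Lemma 3.** *For measurable $f$ and all $x,y$,*
$$U|f|(x)\le\{U(f^2)(y)\}^{1/2}\exp\Big\{\frac{t\,|x-y|^2}{2(1-t)}\Big\}.$$

*Proof.* Put $h=\sqrt{t/(1-t)}\,(x-y)$. A Gaussian change of variable gives
$$U|f|(x)=\mathsf E\Big[\big|f\big(\sqrt t\,y+\sqrt{1-t}\,Z\big)\big|\,e^{\langle h,Z\rangle-|h|^2/2}\Big].$$
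Apply the Cauchy–Schwarz inequality, noting that the exponential factor has second moment $e^{|h|^2}$. ∎

Together they bound a mean under $P^t$ by a quantile under $P$.

**Lemma 4.** *Let $P$ be Gaussian with covariance at most $\kappa I$, and suppose that $\lambda=\kappa t/(1-t)<1$. For measurable $f$ and $M>0$,*
$$\int|f|\,dP^t\le\sqrt M\;P\{U(f^2)\le M\}^{-\lambda/(1-\lambda)}.$$

*Proof.* Let $S=\{U(f^2)\le M\}$. We may assume that $P(S)>0$. Taking the infimum over $y\in S$ in Lemma 3 gives
$$U|f|(x)\le\sqrt M\exp\{\lambda\,d(x,S)^2/(2\kappa)\}.$$
Integrate with respect to $P$ and use Lemma 2. ∎

*The upper bounds in Theorems 2 and 4.* Let $\mathcal P$ be any nonempty family of Gaussian laws with covariance at most $\kappa I$, and let $t<1/(\kappa+1)$. Each $P^t$ has covariance strictly below $2I$, so $dP^t/d\gamma\in L^2(\gamma)$.

Let $h$ be the element of least norm in the closed convex hull of these densities, and put $\mathcal E=\|h\|_{L^2(\gamma)}^2$. This is the energy of the shrunken family. The projection property gives $\langle h,dP^t/d\gamma\rangle\ge\mathcal E$ for every $P\in\mathcal P$. Hence $f=h/\sqrt{\mathcal E}$ satisfies
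$$\int f^2\,d\gamma=1,\qquad\int f\,dP^t\ge\sqrt{\mathcal E}\quad\text{for all }P\in\mathcal P.\tag{10}$$
In the covariance problem, (3) shows that $f=L_{\pi^*}/\sqrt{\mathcal E}$ satisfies (10), and $U(f^2)$ is then the statistic (4).

Consider the test that rejects when $U(f^2)>M$. Since $\int U(f^2)\,d\gamma=1$, its type I error is at most $1/M$. Let $\beta$ be its type II error at $P$. Lemma 4 and (10) give $\sqrt{\mathcal E}\le\sqrt M\,\beta^{-\lambda/(1-\lambda)}$, that is,
$$\beta\le(M/\mathcal E)^{(1-\lambda)/(2\lambda)}.$$
Taking $M=1/\alpha$ proves the first claim of Theorem 2. Taking $M=\mathcal E^{(1-\lambda)/(1+\lambda)}$ makes both error bounds equal to $1/M$ and proves the second. For (5), take $\kappa=3/2$ and $t=1/4$, so that $\lambda=1/2$.

In the mean model $\kappa=1$ and $(1-\lambda)/(1+\lambda)=1-2t$, which gives the upper bound in Theorem 4. The lower bound there follows from (9).

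For Remark 2, first project the densities on the polynomials of degree at most $D$. The resulting $f$ is such a polynomial and still satisfies (10). Lemma 4 does not require $f$ to be nonnegative, and $U$ does not increase degrees.

*Sharpness in Theorem 4.* Let $t>1/2$, choose $c\in(1/t,2)$, and put $m^2=c\log d$ and $\mathcal M_d=\{me_j:j\le d\}$. For every prior, two independent draws coincide with probability at least $1/d$. Therefore $\mathcal E^G(\sqrt t\,\mathcal M_d)\ge d^{tc-1}\to\infty$.

The uniform prior on $\mathcal M_d$ has likelihood ratio $L=d^{-1}\sum_je^{mZ_j-m^2/2}$ under the null. For $1<q<\min(2,2/c)$, the von Bahr–Esseen inequality gives
$$\mathsf E|L-1|^q\le Cd^{1-q}e^{q(q-1)m^2/2}=Cd^{(q-1)(qc/2-1)}\to0.$$
Hence $R^G(\mathcal M_d)\to1$. ∎

*Proof of Theorem 3.* Because $\mathcal C$ is star-shaped, $s\mathcal A(\varepsilon)\subset\mathcal A(s\varepsilon)$ for $0<s\le1$. Also, enlarging a set can only decrease its energy.

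In case (a), $\mathcal E_n(\mathcal A(\varepsilon/b))\le2$. By Lemma 1(b),
$$\mathcal E_n(\mathcal A(\varepsilon))\le\mathcal E_n\big(b\,\mathcal A(\varepsilon/b)\big)\le1+b^2,$$
and Proposition 1 applies.

In case (b), we may assume that $\mathcal A(\varepsilon)$ is nonempty. The set $\mathcal A(\varepsilon)/(4b)$ is contained in $\mathcal A(\varepsilon/(4b))$, so its energy exceeds $2$. Lemma 1(b) gives $\mathcal E_n(\mathcal A(\varepsilon)/4)\ge1+b^2$, and (5) applies. ∎

### 6.3. Proof of Theorem 5

*Lower bound.* If $n_1\le n_2$, restrict both hypotheses to $\Sigma_2=I$. The second sample is then uninformative, and we are left with (1). If $n_2<n_1$, restrict to $\Sigma_1=I$ instead, and use $\mathcal E_n(-\mathcal A)=\mathcal E_n(\mathcal A)$, which follows from (2).

*Upper bound.* Write $\mathcal E=\mathcal E_n(t\mathcal A)$ and $z=\sqrt t\,(X+iY)$. Regard $T^{(2)}$ as a function $T^{(2)}(z)$, and let $|z|$ denote the Frobenius norm.

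The matrices $B$ in (7) have norm at most $1/8$. So $g$ is entire and $|g(z)|\le e^{|z|^2/16}$, which justifies the Gaussian integrations below. Appendix A.1 and (3) give
$$\mathsf E|g(W)|^2=1,\qquad\mathsf E\,g(z)=\mathcal E^{-1/2}\int\det\big(I-t(\Sigma_1-\Sigma_2)B\big)^{-n/2}\,\pi^*(dB)\ge\sqrt{\mathcal E},\tag{11}$$
where the inequality holds under every alternative.

Under the null, let $\Sigma$ be the common covariance. The columns of $\zeta=z+W/\sqrt2$ are independent circular complex Gaussian vectors with covariance $2t\Sigma+I/2\preceq I$. We can thus add an independent circular Gaussian matrix $W'$ so that $\zeta+W'$ has the law of $W$. The mean value property gives $g(\zeta)=\mathsf E_{W'}g(\zeta+W')$. By Jensen's inequality,
$$\mathsf E\,T^{(2)}=\mathsf E|g(\zeta)|^2\le\mathsf E|g(W)|^2=1.$$
So the test that rejects when $T^{(2)}>M$ has level $1/M$.

For the power, we use the reproducing formula
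$$g(z_0+h)=\mathsf E\Big[g\Big(z_0+\frac W{\sqrt2}\Big)\exp\Big\{\sqrt2\sum_{j,k}h_{jk}\overline W_{jk}\Big\}\Big].$$
It follows by expanding in powers of $W$ and using $\mathsf E\,W_{jk}^a\overline W_{jk}^b=a!\,\mathbf 1\{a=b\}$. The squared modulus of the exponential factor has mean $e^{2|h|^2}$. Hence
$$|g(z)|\le T^{(2)}(z_0)^{1/2}\,e^{|z-z_0|^2}\qquad\text{for all }z,z_0.$$

Let $S$ be the set of pairs $(X,Y)$ for which $T^{(2)}\le M$. Since $t=1/(4\kappa)$, the last display gives
$$|g(z)|\le\sqrt M\exp\big\{d((X,Y),S)^2/(4\kappa)\big\}.$$
The pair $(X,Y)$ is Gaussian with covariance at most $\kappa I$. Lemma 2 with $\lambda=1/2$, together with (11), shows that the type II error is at most $(M/\mathcal E)^{1/2}$. Taking $M=\mathcal E^{1/3}$ gives the risk bound. The statement on separation rates follows exactly as in the proof of Theorem 3. ∎

### 6.4. Proof of Theorem 6

The lower bound in (a) follows from (9). For the lower bound in (b), let $q_{1,E}$ be the density conditioned on an event $E$ of probability at least $\delta$. Then $q_1\ge\delta q_{1,E}$, so $\int\min(q_0,q_1)\ge\delta\int\min(q_0,q_{1,E})$, and (9) applies again.

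Both upper bounds come from the following lemma.

**Lemma 5.** *Let $Q_1=\int Q_\omega\,\Lambda(d\omega)$, where each $Q_\omega$ is a nondegenerate Gaussian law with covariance at most $\kappa I$. Let $Q_0$ have a positive density, and suppose that $r=\int\min(q_0,q_1)>0$. Put $t=1/(1+2\kappa)$. Then there is an event $E$ with $\Lambda(E)\ge r/4$ such that $Q_E=\int Q_\omega\,\Lambda(d\omega\mid E)$ satisfies*
$$\int\Big(\frac{dQ_E^t}{dQ_0^t}\Big)^2dQ_0^t\le2^{12}r^{-5}.$$

*Proof.* Let $S=\{q_1\le2q_0/r\}$. Then $Q_0(S^c)\le r/2$ and $r\le Q_1(S)+Q_0(S^c)$, so $Q_1(S)\ge r/2$. It follows that $E=\{\omega:Q_\omega(S)\ge r/4\}$ has $\Lambda(E)\ge r/4$.

Take any $f\ge0$ with $\int f^2\,dQ_0^t=1$, and put
$$M_\omega=\frac8r\int_SU(f^2)\,dQ_\omega.$$
By Markov's inequality, $Q_\omega(S\cap\{U(f^2)>M_\omega\})\le r/8$. For $\omega\in E$ we therefore have $Q_\omega\{U(f^2)\le M_\omega\}\ge r/8$. Lemma 4, with $\lambda=1/2$, gives
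$$\int f\,dQ_\omega^t\le\frac8r\sqrt{M_\omega}.$$
The definition of $S$ gives
$$\int M_\omega\,\Lambda(d\omega\mid E)\le\frac4r\cdot\frac8r\int_SU(f^2)\,dQ_1\le\frac4r\cdot\frac8r\cdot\frac2r\int U(f^2)\,dQ_0=\frac{64}{r^3}.$$
By Jensen's inequality, $\int f\,dQ_E^t\le64r^{-5/2}$. Take the supremum over $f$ and square. ∎

We use the minimax theorem for dominated families [17]: the risk $R_n(\Theta_0,\Theta_1)$ is the supremum of $\int\min(q_0,q_1)$ over finite mixtures.

For (a), apply Lemma 5 with $\omega=\Sigma$. The conditioned prior is again a prior on $\Theta_1$. Hence $r\le2^{12/5}\mathcal E_n(\Theta_0^t,\Theta_1^t)^{-1/5}$ for every pair of mixtures, and $2^{12/5}<6$.

For (b), take $\omega=(A,\xi)$ in (8). The conditional law $Q_\omega$ has covariance at most $I$, so Lemma 5 applies with $\kappa=1$ and $t=1/3$. Moreover, $Q_\omega^t$ is the conditional law in (8) for the pair $(tA,\xi)$. If $r\ge4\delta$, the event $E$ is admissible in the definition of $\mathcal E_n^\delta$, and we conclude as in (a). ∎

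### 6.5. Proof of Proposition 7

Let $A$ and $B$ be independent draws from a prior, and put $u=\operatorname{tr}(AB)$. It suffices to show that
$$\tfrac12\mathsf Ee^{nu/4}\le\mathsf E\det(I-AB)^{-n/2}\le2\,\mathsf Ee^{nu}.\tag{12}$$

In the positive semidefinite case, the eigenvalues of $AB$ lie in $[0,1/2]$. On this interval $x\le-\log(1-x)\le2x$, and (12) follows.

In the Frobenius case, $|u|\le1/2$. Let $M_k=\mathsf EA^{\otimes k}$, so that $\mathsf Eu^k=\|M_k\|^2\ge0$. If $j_1+\dots+j_m=k$, then $\prod_l\operatorname{tr}(AB)^{j_l}$ is the inner product of $A^{\otimes k}$ with a copy of $B^{\otimes k}$ whose $2k$ indices have been permuted. Permuting indices is an isometry, so
$$\mathsf E\prod_l\operatorname{tr}(AB)^{j_l}\le\|M_k\|^2=\mathsf Eu^k.$$
The expansion of
$$\det(I-AB)^{-n/2}=\exp\Big\{\frac n2\sum_{j\ge1}\frac{\operatorname{tr}(AB)^j}j\Big\}$$
in these products converges absolutely and has nonnegative coefficients. Therefore
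$$\mathsf E\det(I-AB)^{-n/2}\le\mathsf E(1-u)^{-n/2}\le\mathsf Ee^{n|u|}\le2\,\mathsf E\cosh(nu)\le2\,\mathsf Ee^{nu}.$$
The last step uses the nonnegativity of the odd moments of $u$.

By Appendix A.1 with $n=1$, the kernel $\det(I-AB)^{-1/2}$ equals $1+u/2$ plus a positive semidefinite kernel. Products of such kernels are positive semidefinite. Using the odd moments once more,
$$\mathsf E\det(I-AB)^{-n/2}\ge\mathsf E(1+u/2)^n\ge\tfrac12\mathsf E(1+|u|/2)^n\ge\tfrac12\mathsf Ee^{nu/4}.\qquad∎$$

### 6.6. Proof of Theorem 8

Under the alternative, $X=\sqrt\theta\,v\xi^\top+Z$ with $\xi\sim N_n(0,I)$. Given $(v,\xi)$, this is a mean model. Let $m_n(y)=\mathsf Ee^{yw_1}$, where $w$ is uniform on the unit sphere of $\mathbb R^n$. The function $m_n$ is even and increasing in $|y|$, and Appendix A.2 shows that
$$\cosh^n(x/2)\le m_n(nx)\le\cosh^n(2x).\tag{13}$$
The series of $\cosh^n$ has only even powers and nonnegative coefficients. Thus, for each prior and hence for the infimum $J$, multiplying $\theta$ by $s\le1$ multiplies the excess over $1$ by at most $s^2$.

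*Lower bound.* Fix $0<\theta'<\theta_n(V)$. Then $J(\theta')<2$, so some prior has $\mathsf E\cosh^n(\theta'v^\top\tilde v)\le2$. Condition on the event $|\xi|^2\le n/\delta$, which has probability at least $1-\delta$. The direction of $\xi$ remains uniform. If $2\theta\le\delta\theta'$, the second moment of the conditioned likelihood ratio is
$$\mathsf E\,m_n\big(\theta\,v^\top\tilde v\,|\xi||\tilde\xi|\big)\le\mathsf E\cosh^n(2\theta\,v^\top\tilde v/\delta)\le1+\Big(\frac{2\theta}{\delta\theta'}\Big)^2.$$
By (9), the risk is at least $(1-\delta)\{1-\theta/(\delta\theta')\}$. This is at least $1-r$ when $\delta=r/2$, $\theta'=\theta_n(V)/2$ and $\theta\le\delta^2\theta'$.

*Upper bound.* For $0<\delta<1/e$, let $\mathcal M=\{\sqrt\theta\,v\xi^\top:v\in V,\ |\xi|^2\ge\delta n\}$. By convexity and invariance, averaging a prior on $\mathcal M$ over rotations of $\xi$ cannot increase its energy. So (13) gives
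$$\mathcal E^G(\mathcal M/\sqrt3)\ge\inf_\pi\mathsf E\,m_n(\theta\delta n\,v^\top\tilde v/3)\ge J(\theta\delta/6).$$
Chernoff's bound gives $\mathsf P(|\xi|^2<\delta n)\le(e\delta)^{1/2}$. By Theorem 4 with $t=1/3$, the risk is at most
$$(e\delta)^{1/2}+2J(\theta\delta/6)^{-1/3}.$$
If $b\ge1$ and $\theta\delta/6>b\,\theta_n(V)$, then $J(\theta\delta/6)\ge1+b^2$. Choosing $\delta$ small and then $b$ large, in terms of $r$ only, completes the proof. ∎

## Appendix: Technical details

### A.1. Complex Gaussian integrals

Let $\zeta$ be a complex vector whose real and imaginary parts are centered and jointly Gaussian, and put $C=\mathsf E\zeta\zeta^\top$. Let $B$ be symmetric, with $\|BC\|<1$ and $\mathsf Ee^{\|B\||\zeta|^2/2}<\infty$. Then
$$\mathsf Ee^{\frac12\zeta^\top B\zeta}=\exp\Big\{\frac12\sum_{j\ge1}\frac{\operatorname{tr}(BC)^j}j\Big\}=\det(I-BC)^{-1/2}.\tag{14}$$
Indeed, by Isserlis's formula, $\mathsf E(\zeta^\top B\zeta)^k$ is the same polynomial in the entries of $C$ as for a real Gaussian vector. The Taylor coefficients in $B$ of the two sides of (14) agree for real positive definite $C$, and hence for all symmetric $C$. Dominated convergence allows us to sum the series.

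Applied to the columns of $\sqrt t\,(X+iY)$, for which $C=t(\Sigma_1-\Sigma_2)$, this gives the second identity in (11).

Now apply (14) to each column of $W$ stacked on its conjugate. For real symmetric $A$ and $B$ of norm less than one, we obtain
$$\mathsf E\Big[e^{\frac12\operatorname{tr}(W^\top AW)}\ \overline{e^{\frac12\operatorname{tr}(W^\top BW)}}\Big]=\det(I-AB)^{-n/2}.$$
This gives the first identity in (11).

Homogeneous polynomials in $W$ of different degrees are orthogonal, so the last display also gives
$$\det(I-AB)^{-n/2}=\sum_{k\ge0}\frac1{4^k(k!)^2}\,\mathsf E\Big[\{\operatorname{tr}(W^\top AW)\}^k\ \overline{\{\operatorname{tr}(W^\top BW)\}^k}\Big].$$
The $k$th term is a positive semidefinite kernel, homogeneous of degree $k$ in each argument. The first two terms are $1$ and $\frac n2\operatorname{tr}(AB)$.

### A.2. Proof of (13)

We have $|w_1|\le1$ and $\mathsf Ew_1^{2k}\le(2k-1)!!\,n^{-k}$. Hence $m_n(nx)\le\exp\{n\min(|x|,x^2/2)\}$. For $|x|\ge1$ we have $\cosh2x\ge e^{2|x|}/2\ge e^{|x|}$. For $|x|\le1$ we have $\cosh2x\ge1+2x^2\ge e^{x^2/2}$. This proves the upper bound.

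For the lower bound, rotation invariance gives $m_n(nx)=\mathsf E\exp(\sqrt n\,x\sum_jw_j)$. Condition on the signs of the $w_j$, which are independent and uniform, and apply Jensen's inequality. This yields
$$m_n(nx)\ge\cosh^n\big(\sqrt n\,x\,\mathsf E|w_1|\big).$$
For $\xi\sim N_n(0,I)$ we have $\sqrt{2/\pi}=\mathsf E|\xi_1|=\mathsf E|\xi|\,\mathsf E|w_1|\le\sqrt n\,\mathsf E|w_1|$. Since $\sqrt{2/\pi}>1/2$, the lower bound follows.

## References

[1] Addario-Berry, L., Broutin, N., Devroye, L. and Lugosi, G. (2010). On combinatorial testing problems. *Ann. Statist.* **38** 3063–3092.

[2] Arias-Castro, E., Bubeck, S. and Lugosi, G. (2012). Detection of correlations. *Ann. Statist.* **40** 412–435.

[3] Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. *IEEE Trans. Inform. Theory* **64** 4872–4894.

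[4] Baraud, Y. (2002). Non-asymptotic minimax rates of testing in signal detection. *Bernoulli* **8** 577–606.

[5] Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform. *Comm. Pure Appl. Math.* **14** 187–214.

[6] Berthet, Q. and Rigollet, P. (2013). Optimal detection of sparse principal components in high dimension. *Ann. Statist.* **41** 1780–1815.

[7] Bresler, G. and Harbuzova, A. (2025). Computational equivalence of spiked covariance and spiked Wigner models via Gram–Schmidt perturbation. arXiv:2503.02802.

[8] Butucea, C. and Zgheib, R. (2016). Sharp minimax tests for large covariance matrices and adaptation. *Electron. J. Stat.* **10** 1927–1972.

[9] Cai, T.T., Liu, W. and Xia, Y. (2013). Two-sample covariance matrix testing and support recovery in high-dimensional and sparse settings. *J. Amer. Statist. Assoc.* **108** 265–277.

[10] Cai, T.T. and Ma, Z. (2013). Optimal hypothesis testing for high dimensional covariance matrices. *Bernoulli* **19** 2359–2388.

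[11] Cai, T.T., Ma, Z. and Wu, Y. (2015). Optimal estimation and rank detection for sparse spiked covariance matrices. *Probab. Theory Related Fields* **161** 781–815.

[12] Chen, S.X., Zhang, L.X. and Zhong, P.S. (2010). Tests for high-dimensional covariance matrices. *J. Amer. Statist. Assoc.* **105** 810–819.

[13] Collier, O., Comminges, L. and Tsybakov, A.B. (2017). Minimax estimation of linear and quadratic functionals on sparsity classes. *Ann. Statist.* **45** 923–958.

[14] Hansen, P.R., Ploberger, W. and Tong, C. (2026). Local optimality and rigidity of Frobenius tests for dense high-dimensional covariance alternatives. arXiv:2609.27200.

[15] Ingster, Yu.I. and Suslina, I.A. (2003). *Nonparametric Goodness-of-Fit Testing Under Gaussian Models*. New York: Springer.

[16] Knight, P. and Chhor, J. (2026). Minimax optimal submatrix detection: Sharp non-asymptotic rates. arXiv:2605.09569.

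[17] Kraft, C. (1955). Some conditions for consistency and uniform consistency of statistical procedures. *Univ. California Publ. Statist.* **2** 125–141.

[18] Kunisky, D., Wein, A.S. and Bandeira, A.S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

[19] Li, J. and Chen, S.X. (2012). Two sample tests for high-dimensional covariance matrices. *Ann. Statist.* **40** 908–940.

[20] Maurey, B. (1991). Some deviation inequalities. *Geom. Funct. Anal.* **1** 188–197.

[21] Onatski, A., Moreira, M.J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* **41** 1204–1231.

[22] Perry, A., Wein, A.S., Bandeira, A.S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: Spiked random matrix models. *Ann. Statist.* **46** 2416–2451.

[23] Wang, F.-Y. (1997). Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. *Probab. Theory Related Fields* **109** 417–424.

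[24] Wei, Y., Wainwright, M.J. and Guntuboyina, A. (2019). The geometry of hypothesis testing over convex cones: Generalized likelihood ratio tests and minimax radii. *Ann. Statist.* **47** 994–1024.
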